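\documentclass[]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{expl}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\rto}{\dashrightarrow}
\begin{document}
\title{Regular Yang--Baxter maps are algebraically integrable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Veselov asked whether the transfer dynamics of a birational Yang--Baxter (YB) map is integrable. We prove that it is for every regular YB map, that is, for every parametric YB map which reduces to the permutation at equal parameters. No Lax matrix, Poisson structure or quadrirationality is assumed, and the dimension and the period are arbitrary. The transfer maps have rational integrals whose general level sets are birational to commutative algebraic groups, and a subgroup of finite index acts on these groups by translations. Every orbit that avoids the singularities is linearized in the same way, and degrees and heights grow at most quadratically. For symplectic maps Liouville integrability follows from the vanishing of certain constants, for which we give a simple criterion. The linearization theorem also holds for regular quad--graph equations that are consistent around the cube, with any number of components.
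\end{abstract}

\section{Introduction}

The study of set--theoretical solutions of the quantum Yang--Baxter equation was proposed by Drinfeld \cite{Dr}. Veselov \cite{V1} attached to such a solution a hierarchy of commuting \emph{transfer maps}, and asked whether they are integrable, and in what sense, when the solution is birational. He called this the main challenge of the subject. In \cite{V2} he suggested that the answer should be a set--theoretical version of finite--gap theory. The parallel principle for equations on quad--graphs is that consistency around the cube means integrability \cite{ABS1}.

The evidence has come from particular families, through Lax matrices and spectral curves in the manner of \cite{MV}. Kouloukas and Papageorgiou \cite{KP1} constructed symplectic YB maps by re--factorizing $2\times2$ matrix pencils, and larger matrices were treated in \cite{KP2,APK}. For arbitrary period, integrability has been established for Adler's map and polygon recutting \cite{Ad,Iz} and for geometric $R$--matrices and their cluster versions \cite{ILP,GR}, among others. This approach needs a Lax matrix to begin with, and then a proof, family by family, that its spectral invariants are sufficiently many.

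We show that integrability follows from the YB equation itself, together with one condition that can be read off the formulae: at equal parameters the map is the permutation. As in the quantum theory, we call such maps \emph{regular}. The maps of \cite{KP1}, quadrirational or not, are regular, and so are the other standard parametric examples listed in section 2. Without some such condition the answer to Veselov's question is negative.

The proof starts from the multivalued transfer correspondence described in \cite{V2}. Regularity singles out one branch of it, which passes through all the transfer maps. Expanding this branch in the spectral parameter gives commuting rational vector fields. This step is the analogue of extracting local Hamiltonians from a quantum transfer matrix, and of the Gardner method for symmetries of quad--graph equations \cite{Ra}. The main point is that the graphs of all iterates of the ratios of transfer maps, restricted to an orbit of these fields, are leaves of a single foliation with algebraic leaves. Their degrees are therefore bounded, and a theorem of Weil produces an algebraic group. The argument is in the spirit of the Weierstrass--Painlev\'e theory of algebraic addition theorems. Algebraic families of commuting single--valued maps were studied in \cite{CRX,RUS}.

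Section 2 contains the definitions and the main result, Theorem \ref{main}. The vector fields are constructed in section 3, and the integrals and the linearization in section 4. Section 5 deals with symplectic maps and section 6 with quad--graph equations. Some open questions are collected in section 7. The growth estimates are proved in an appendix.

\section{Yang--Baxter Maps and Transfer Dynamics}\label{sec2}

Varieties are complex and quasi--projective. \emph{General} means outside a proper algebraic subset, and \emph{very general} means outside countably many of them.

Let $\pi:X\to P$ be a dominant morphism of irreducible varieties whose general fibre $X_\alpha=\pi^{-1}(\alpha)$ is irreducible. We call $\pi(x)$ the parameter of $x$. The usual case is $X=\mathcal X\times\C^p$, $P=\C^p$. A \emph{parametric YB map} is a birational map
$$R:X\times X\rto X\times X,\qquad (x,y)\mapsto(u,v),\qquad \pi(u)=\pi(x),\quad \pi(v)=\pi(y),$$
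such that $R_{23}R_{13}R_{12}=R_{12}R_{13}R_{23}$. Put $r(x,y)=(v,u)$, and let $r_i$ act as $r$ on the factors $i,i+1$ of a power of $X$. The YB equation is equivalent to
\begin{equation}\label{braid}
r_1r_2r_1=r_2r_1r_2 .
\end{equation}

Let $X'\subset X$ be the open set on which $\pi$ is a submersion of smooth varieties. The variety $\Delta=\{(x,y)\in X'\times X':\pi(x)=\pi(y)\}$ is smooth and irreducible. We call $R$ \emph{regular} if it is defined at a general point of $\Delta$ and
\begin{equation}\label{reg}
R(x,y)=(y,x),\quad\text{that is}\quad r(x,y)=(x,y),\qquad\text{on }\Delta .
\end{equation}

\begin{expl}\label{ex1}
Let $B\in GL_2(\C)$, and write $\det(x-\zeta B)=f_2\zeta^2-f_1(x)\zeta+f_0(x)$ for a $2\times2$ matrix $x$. The general YB map of \cite{KP1} is
\begin{gather*}
u=P_2P_1^{-1}B,\qquad v=B^{-1}(yB+Bx-uB),\\
P_1=f_2(yB+Bx)-f_1(x)B^2,\qquad P_2=f_2\,yx-f_0(x)B^2,
\end{gather*}
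with $\pi=(f_0,f_1)$. If $\pi(x)=\pi(y)$, the Cayley--Hamilton theorem for $yB^{-1}$ gives $P_2=yB^{-1}P_1$. Since $\det P_1\not\equiv0$ on $\Delta$ (see Example \ref{ex2}), the map is regular. Its non--quadrirational limits are
\begin{equation}\label{AY}
u=\Big(y_1-\frac{(\alpha-\beta)x_1}{1+x_1y_2},\ y_2\Big),\qquad
v=\Big(x_1,\ x_2+\frac{(\alpha-\beta)y_2}{1+x_1y_2}\Big),
\end{equation}
\begin{equation}\label{KdV}
u=\Big(y_1+\frac{\alpha-\beta}{x_1+y_2},\ y_2\Big),\qquad
v=\Big(x_1,\ x_2-\frac{\alpha-\beta}{x_1+y_2}\Big),
\end{equation}
and they are visibly regular. So are Adler's map, the maps $F_{\rm I},\dots,F_{\rm V}$ of \cite{ABS2}, and the interaction map of matrix KdV solitons on projectors of rank one \cite{V1}. The geometric $R$--matrix on $\C^n\times\C^n$ (see \cite{V2}) is regular with $\pi(x)=x_1\cdots x_n$. In general, regularity holds whenever $R$ is defined on an open part of $\Delta$ and is there the unique solution of a Lax equation $L(u;\alpha)L(v;\beta)=L(y;\beta)L(x;\alpha)$.
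\end{expl}

From now on $R$ is regular.

\begin{prop}\label{rev}
$R$ is reversible, that is, $r^2=\id$.
\end{prop}

\begin{proof}
Take $(x,y,z)$ near a general point of $X_\alpha^3$, for general $\alpha$, and suppose that $\pi(x)=\pi(z)$. The middle factor on each side of (\ref{braid}) acts on a pair in $\Delta$. Hence $r_1^2(x,y,z)=r_2^2(x,y,z)$. So the first entry of $r^2(x,y)$ is $x$, and the second entry of $r^2(y,z)$ is $z$. Both $(x,y)$ and $(y,z)$ range over open subsets of $X\times X$.
\end{proof}

Fix a period $N\ge2$ and put $M=X^N$. The \emph{transfer maps} of \cite{V1} are $T_i=R_{i,i+N-1}\cdots R_{i,i+1}$, with indices modulo $N$. In terms of the cyclic shift $\sigma(x_1,\dots,x_N)=(x_N,x_1,\dots,x_{N-1})$ they read
\begin{equation}\label{T}
T_1=\sigma\, r_{N-1}\cdots r_1,\qquad T_i=\sigma^{i-1}T_1\sigma^{1-i}.
\end{equation}
They commute (see \cite{V1}, or Proposition \ref{back} below). The maps $r_1,\dots,r_{N-1}$ satisfy the relations of the symmetric group, so $T_N\cdots T_1=(r_{N-1}\cdots r_1)^N=\id$. Let $\Gamma$ be the group of all $T^k=T_1^{k_1}\cdots T_N^{k_N}$, $k\in\Z^N$. Its subgroup $\Gamma_0$ generated by the maps $\gamma_j=T_1^{-1}T_j$ has index at most $N$.

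A point $x\in M$ is \emph{nonsingular} if every $\gamma\in\Gamma$ is a local isomorphism at $x$. Nonsingular points form a $\Gamma$--invariant set. A \emph{phase space} is an irreducible closed $\Gamma$--invariant subvariety $Z\subset M$ that contains a nonsingular point. Its very general points are then nonsingular, and $\Gamma$ acts on it birationally. The main examples are $M$ itself and
$$M_a=X_{\alpha_1}\times\dots\times X_{\alpha_N},\qquad a=(\alpha_1,\dots,\alpha_N).$$
Here $a$ is any \emph{admissible} value: the $X_{\alpha_i}$ are irreducible, and $R$ restricts to a birational map of $X_{\alpha_i}\times X_{\alpha_j}$ for $i\ne j$. The $\alpha_i$ need not be distinct.

\begin{thm}\label{main}
Let $R$ be a regular YB map and let $N\ge2$.

{\rm(i)} For every phase space $Z$ there are a subgroup $H\subset\Gamma$ of finite index and a dominant rational map $J:Z\rto Q$, invariant under $H$, with the following property. The general fibre of $J$ is birational to a connected commutative algebraic group, on which $H$ acts by translations. The groups, the birational maps and the translations form algebraic families over a finite cover of an open subset of $Q$.

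{\rm(ii)} For every nonsingular point $x$ there are a subgroup $H\subset\Gamma$ of finite index, a connected commutative algebraic group $G$, a homomorphism $\rho:H\to G$, and a birational map $\psi$ from $G$ to the Zariski closure of $Hx$, such that $\psi$ is a local isomorphism at each point of $\rho(H)$ and
$$\gamma x=\psi(\rho(\gamma))\qquad\text{for all }\gamma\in H.$$

{\rm(iii)} On every phase space $\deg T^k=O(|k|^2)$. If $X$, $R$ and a nonsingular point $x$ are defined over $\overline{\mathbb Q}$, then the logarithmic height of $T^kx$ is $O(|k|^2)$.
\end{thm}

As a complex Lie group $G=\C^g/\Lambda$, with $\Lambda$ discrete. So (ii) says that
$$T^kx=\Theta(k_1w_1+\dots+k_Nw_N),\qquad T^k\in H,$$
where $w_i\in\C^g$ and the components of $\Theta$ are abelian functions, possibly degenerate. This is the form of a finite--gap solution.

\begin{rem}
Regularity cannot be omitted. Lyubashenko's map $R(x,y)=(f(x),f^{-1}(y))$ is a reversible YB map for every birational $f$ \cite{Dr,V1}. If $f$ is a H\'enon map, the degrees of the iterates of $T_1$ grow exponentially.
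\end{rem}

\section{Commuting flows from the transfer correspondence}\label{sec3}

A holomorphic map between open subsets of smooth varieties is a \emph{Nash map} if its graph lies in an algebraic set of the same dimension. Compositions of Nash maps, their local inverses and the implicit functions they define are Nash maps.

A \emph{base point} is a point $x^0\in M$ such that every pair $(x^0_{i-1},x^0_i)$, $i\in\Z/N$, lies in $\Delta$ and in the domain of $r$. For general $\alpha$, a general point of $X_\alpha^N$ is a base point. We fix a base point $x^0$ and put $\alpha_0=\pi(x_i^0)$. Its cyclic shifts are base points too. Each germ below is taken at whichever of these points a composition requires.

\begin{prop}\label{back}
For $(x,\lambda)\in M\times P$ near $(x^0,\alpha_0)$ the system
\begin{equation}\label{sys}
r(y_{i-1},x_i)=(x_i',y_i),\qquad \pi(y_i)=\lambda,\qquad i\in\Z/N,
\end{equation}
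has a unique solution with $y$ near $x^0$. The map $\T_\lambda(x)=x'$ is a Nash map of $(x,\lambda)$. It preserves each $\pi(x_i)$ and is locally invertible in $x$. Moreover $\T_{\alpha_0}(x^0)=\sigma x^0$ and
\begin{equation}\label{comm}
\T_\lambda\T_\mu=\T_\mu\T_\lambda,\qquad \T_{\pi(x_j)}(x)=T_j(x)\quad (j=1,\dots,N).
\end{equation}
\end{prop}

\begin{proof}
Near each $x_i^0$ use coordinates in which $\pi$ is a projection. We have to solve $y_i=u(y_{i-1},x_i)$ for the fibre coordinates of the $y_i$. At $x=x^0$, $\lambda=\alpha_0$, the right side equals $x_i^0$ for all $y_{i-1}$, by (\ref{reg}). So the Jacobian of the system is the identity, and the implicit function theorem applies. We have $\pi(x_i')=\pi(x_i)$. On the fibre of $M\to P^N$ through $x^0$ the map $\T_{\alpha_0}$ equals $\sigma$. Hence $\T_\lambda$ is locally invertible.

Let $\lambda=\pi(x_1)$. The equation with $i=1$ gives $y_1=x_1$ and $x_1'=y_N$. The other equations then say that $(x_2',\dots,x_N',y_N)=r_{N-1}\cdots r_1(x)$. So $x'=T_1(x)$. The case of $T_j$ follows by cyclic symmetry.

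Finally let $x'=\T_\mu(x)$ and $x''=\T_\lambda(x')$, with auxiliary variables $y_i$ and $z_i$ respectively. Then $(z_i,y_i)$ is near $(x^0_{i-1},x^0_i)$, and so is $(\tilde y_i,\tilde z_i)=r(z_i,y_i)$. By construction
$$r_2r_1r_2(z_{i-1},y_{i-1},x_i)=(x_i'',\tilde y_i,\tilde z_i).$$
By (\ref{braid}) this equals $r_1r_2(\tilde y_{i-1},\tilde z_{i-1},x_i)$. Thus there is $\hat x_i$ such that
$$r(\tilde z_{i-1},x_i)=(\hat x_i,\tilde z_i),\qquad r(\tilde y_{i-1},\hat x_i)=(x_i'',\tilde y_i).$$
Since $\pi(\tilde z_i)=\lambda$ and $\pi(\tilde y_i)=\mu$, uniqueness gives $\hat x=\T_\lambda(x)$ and $x''=\T_\mu(\hat x)$.
\end{proof}

Let $t=(t_1,\dots,t_p)$ be rational functions on $P$ that are local coordinates at $\alpha_0$. For small $s\in\C^p$ put
\begin{equation}\label{S}
S_s(x)=T_1^{-1}\T_\lambda(x),\qquad\text{where}\quad t(\lambda)=t(\pi(x_1))+s .
\end{equation}
This is a Nash map of $(s,x)$, and $S_0=\id$. On a fibre $M_a$ it equals $\T_{\alpha_1}^{-1}\T_\lambda$ with $\lambda$ constant. By (\ref{comm}) the maps $S_s$ commute, and
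\begin{equation}\label{gamma}
\gamma_j(x)=S_{s_j(x)}(x),\qquad s_j(x)=t(\pi(x_j))-t(\pi(x_1)).
\end{equation}
Define vector fields near $x^0$ by
\begin{equation}\label{W}
W_{l,s}=(dS_s)^{-1}\frac{\partial S_s}{\partial s_l}=\sum_{m\in\Z_{\ge0}^p}V_{l,m}\,s^m,\qquad l=1,\dots,p .
\end{equation}
They are tangent to the fibres $M_a$.

\begin{prop}\label{fields}
The $V_{l,m}$ are rational vector fields on $M$. They commute with each other, and they are preserved by every $S_s$ and by $\Gamma_0$.
\end{prop}

\begin{proof}
Take rational functions as local coordinates, so that partial derivatives of rational functions are rational. Implicit differentiation of (\ref{sys}) expresses every partial derivative of $x'$ with respect to $(x,\lambda)$ as a rational function of $(x,y)$, defined at $(x^0,x^0)$. For $\lambda=\pi(x_1)$ the solution $y_1=x_1$, $y_i=u(y_{i-1},x_i)$ is rational in $x$. Since $T_1^{-1}$ is rational, all partial derivatives of $S_s(x)$ at $s=0$ are rational in $x$. Hence so are the $V_{l,m}$.

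Let $e_l$ be the $l$-th basis vector of $\C^p$ and put
\begin{equation}\label{E}
E^{\tau}_{l,s}=S_s^{-1}S_{s+\tau e_l}.
\end{equation}
This map is the identity at $\tau=0$, and its $\tau$--derivative there is $W_{l,s}$. It commutes with every $S_{s'}$, so $S_{s'}$ preserves $W_{l,s}$ and all the $V_{l,m}$. Therefore $E^\tau_{l',s'}$ preserves $W_{l,s}$ as well, and differentiating in $\tau$ gives $[W_{l',s'},W_{l,s}]=0$.

On each $M_a$ the map $\gamma_j$ is one of the $S_s$, by (\ref{gamma}). So it preserves the $V_{l,m}$ near $x^0$. Being identities between rational objects, the commutation relations and the invariance under $\gamma_j$ hold on all of $M$.
\end{proof}

We fix a polydisc $D$ about $0\in\C^p$ and a connected neighbourhood $U$ of $x^0$, so small that the formulae of this section hold for $s,s'\in D$ and $x\in U$, and that $s_j(U)\subset D$ for all $j$.

\section{Integrals and Linearization}\label{sec4}

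Fix a projective closure $\overline M$ of $M$. Degrees of subvarieties of $\overline M\times\overline M$ refer to the Segre embedding, and $\Gr(\gamma)$ denotes the closure of the graph of $\gamma$.

\subsection{Algebraic leaves}

Suppose that $d$ commuting vector fields are linearly independent at a point. The \emph{leaf} through this point is the germ of their $d$--dimensional integral manifold. Its Zariski closure is irreducible, and the leaf is called \emph{algebraic} if this closure has dimension $d$. The next lemma is a version of a standard fact on foliations.

\begin{lem}\label{leaves}
Let $Y$ be a smooth irreducible locally closed subvariety of a projective space. Let $\xi_1,\dots,\xi_d$ be commuting algebraic vector fields, defined and linearly independent everywhere on $Y$. If the leaves through the points of a non--empty Euclidean open set are algebraic, then all leaves are algebraic and their closures have bounded degree.
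\end{lem}

\begin{proof}
Let $\mathcal C_e$ be the Chow variety of effective $d$--cycles of degree $e$ on $\overline Y$. It is projective, and the incidence set $\{(c,y):y\in|c|\}$ is closed in $\mathcal C_e\times Y$. Let $F_i$ be local equations of this set. The support $|c|$ contains the leaf through $y$ if and only if all the functions $\xi_1^{m_1}\cdots\xi_d^{m_d}F_i$ vanish at $(c,y)$, since these are the Taylor coefficients of $F_i(c,\cdot)$ along the leaf, up to factorials. This is a Zariski closed condition. As $\mathcal C_e$ is projective, the set $Y_e$ of points whose leaf lies in a cycle of degree $e$ is Zariski closed in $Y$. The union of the $Y_e$ contains an open set. By Baire's theorem $Y_e=Y$ for some $e$.
\end{proof}

Let $d$ be the rank of the family $\{V_{l,m}\}$ over $\C(M)$, and choose a basis $V_1,\dots,V_d$ among its members. Let $M^\circ$ be the Zariski open set of smooth points of $M$ at which $V_1,\dots,V_d$ are defined and independent. At a point $x\in U\cap M^\circ$ the vectors $W_{l,s}(x)$, $1\le l\le p$, $s\in D$, span the same space as $V_1(x),\dots,V_d(x)$.

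\begin{prop}\label{key}
Let $x\in U$ be a nonsingular point with $\Gamma_0x\subset M^\circ$. Let $Y\subset\overline M$ be the Zariski closure of the leaf of $V_1,\dots,V_d$ through $x$. Then $\dim Y=d$, the group $\Gamma_0$ preserves $Y$, and the degrees of $\Gr(\gamma|_Y)$, $\gamma\in\Gamma_0$, are bounded.
\end{prop}

\begin{proof}
The maps (\ref{E}) are defined near $x$ for small $\tau$, and they preserve all the fields (\ref{W}). Hence
$$\frac{\partial}{\partial\tau}E^\tau_{l,s}(z)=dE^\tau_{l,s}\,W_{l,s+\tau e_l}(z)=W_{l,s+\tau e_l}\big(E^\tau_{l,s}(z)\big),$$
so they move each point $z$ along its leaf. Choose $d$ pairs $(l,s)$ for which the vectors $W_{l,s}(x)$ are independent. Denote the corresponding maps (\ref{E}) by $E_1^\tau,\dots,E_d^\tau$, and put
$$\Psi_\tau=E_1^{\tau_1}\cdots E_d^{\tau_d},\qquad \tau\in\C^d\ \text{small}.$$
Then $\tau\mapsto\Psi_\tau(x)$ is a Nash parametrization of the leaf through $x$. Hence $\dim Y=d$.

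The $V_i$ are tangent to $Y$ on a Zariski dense subset. So their local flows preserve $Y^\circ=Y\cap M^\circ$ and its singular locus. The latter has dimension less than $d$, so it is empty. Thus $Y^\circ$ is smooth, and its germ at any of its points is the leaf through that point.

Next, $\partial S_s(x)/\partial s_l=W_{l,s}(S_s(x))$ shows that $S_s(x)$ lies on the leaf through $x$ for small $s$. By the identity theorem $S_s(x)\in Y$ for all $s\in D$. In particular $\gamma_jx\in Y^\circ$, by (\ref{gamma}). Now $\gamma_j$ is a local isomorphism at $x$ and preserves the $V_i$. So it maps the germ of $Y$ at $x$ onto the germ of $Y$ at $\gamma_jx$. Therefore $\gamma_j^{\pm1}$, and hence all of $\Gamma_0$, restrict to birational maps of $Y$.

On $Y^\circ\times Y^\circ$ consider the $d$ commuting independent fields $\xi_i=(V_i,V_i)$. The graph of a local map of $Y^\circ$ that preserves the $V_i$ is an integral manifold of the $\xi_i$. This applies to the restrictions of the $\Psi_\tau$, whose graphs are algebraic. The map $(\tau,z)\mapsto(z,\Psi_\tau z)$ from $\C^d\times Y^\circ$ to $Y^\circ\times Y^\circ$ is a local isomorphism at $(0,x)$, so these graphs fill a neighbourhood of $(x,x)$. By Lemma \ref{leaves} the closures of all leaves of the $\xi_i$ have bounded degree. But for $\gamma\in\Gamma_0$ the closure of the leaf through $(x,\gamma x)$ is exactly $\Gr(\gamma|_Y)$.
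\end{proof}

\subsection{Degrees on orbit closures}

We now pass from very general points near $x^0$ to all nonsingular points.

\begin{prop}\label{bound}
Let $x\in M$ be nonsingular, and let $H\subset\Gamma_0$ be a subgroup such that the Zariski closure $O\subset\overline M$ of $Hx$ is irreducible. Then the degrees of $\Gr(\gamma|_O)$, $\gamma\in H$, are bounded.
\end{prop}

\begin{proof}
Say that a nonsingular point $z$ has property $(B_e)$ if, for every $\gamma\in\Gamma_0$, some effective $d$--cycle of degree at most $e$ on $\Gr(\gamma)$ contains all the points $(\delta z,\gamma\delta z)$, $\delta\in\Gamma_0$. By Proposition \ref{key} a very general point of $U$ has $(B_e)$ for some $e$. By Baire's theorem there is one $e$ for which $(B_e)$ holds on a Zariski dense subset of $M$.

We claim that every nonsingular point has $(B_e)$. Fix $\gamma$, and let $\mathcal C$ be the projective variety of effective $d$--cycles of degree at most $e$ on $\Gr(\gamma)$. For a finite set $\Sigma\subset\Gamma_0$ let $M_\Sigma$ be the open set where $\delta$ and $\gamma\delta$ are defined for all $\delta\in\Sigma$. The set
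$$\{(c,z)\in\mathcal C\times M_\Sigma:\ (\delta z,\gamma\delta z)\in|c|\ \text{ for all }\delta\in\Sigma\}$$
is closed. Its projection to $M_\Sigma$ is closed and dense, hence onto. Over a nonsingular point $z$ the fibres of these sets are non--empty closed subsets of $\mathcal C$, which decrease as $\Sigma$ grows. They have a common point, and the claim follows.

Now let $\gamma\in H$, and let $c$ be the cycle given by $(B_e)$ at $x$. The intersection $|c|\cap(O\times\overline M)$ contains $\Gr(\gamma|_O)$. The two sets coincide over the domain of $\gamma$, because $|c|\subset\Gr(\gamma)$. So $\Gr(\gamma|_O)$ is an irreducible component of the intersection. By B\'ezout's inequality \cite[Example 8.3.1]{Fu} its degree is at most $e\deg(O\times\overline M)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We use two known theorems.

\begin{itemize}
\item[(W)] \emph{Weil's regularization theorem} (\cite{We}; for this form see \cite{Ca,Ya}). Let $H$ be a group of birational maps of an irreducible projective variety $O$ whose graphs have bounded degree. Then there are a birational map $\varphi:O\rto O'$ and an algebraic group $G$, acting faithfully on $O'$ by automorphisms, such that $\varphi H\varphi^{-1}\subset G$.
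\item[(R)] \emph{The dynamical Rosenlicht theorem} \cite[Theorem 1.2]{BGR}. Let a countable group $H$ act birationally on an irreducible variety $Z$, and let $J:Z\rto Q$ be given by $\C(Q)=\C(Z)^H$. Then the orbit of a very general point is Zariski dense in the fibre of $J$ through that point.
\end{itemize}

\begin{proof}[Proof of {\rm(ii)}]
Among the subgroups $H\subset\Gamma_0$ of finite index choose one for which $O=\overline{Hx}$ is minimal. The group $H$ permutes the components of $O$. The stabilizer of a component through $x$ has finite index, and the orbit of $x$ under it stays in that component. So $O$ is irreducible.

By Proposition \ref{bound} we can apply (W). We get $\varphi:O\rto O'$ and a homomorphism $\rho:H\to G$. Replace $G$ by the Zariski closure of $\rho(H)$, which is commutative. The map $\varphi$ is a local isomorphism at some point of the dense orbit $Hx$. By equivariance it is one at every point of this orbit. The $G$--orbit of $\varphi(x)$ is dense in $O'$. Since $G$ is commutative, the stabilizer of $\varphi(x)$ fixes this orbit pointwise, and so it is trivial. Thus $g\mapsto g\varphi(x)$ is an open embedding of $G$ in $O'$. In particular $G$ is connected. We take $\psi(g)=\varphi^{-1}(g\varphi(x))$.
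\end{proof}

\begin{proof}[Proof of {\rm(i)}]
Let $L$ be the algebraic closure of $\C(Z)^\Gamma$ in $\C(Z)$. It is a finite extension of $\C(Z)^\Gamma$, so the subgroup $H\subset\Gamma_0$ acting trivially on $L$ has finite index. Since $\C(Z)^H$ is algebraic over $\C(Z)^\Gamma$, we have $\C(Z)^H=L$. Define $J:Z\rto Q$ by $\C(Q)=L$. Its generic fibre is geometrically irreducible. By (R), for very general $x$ the set $\overline{Hx}$ is the closure of the fibre through $x$, and so it is irreducible. The second paragraph of the proof of (ii) therefore applies with this same $H$. It shows that a very general fibre has the required form.

Let $k_0\subset\C$ be a countable algebraically closed field over which $Z$, $J$ and the action of $H$ are defined. Take such a very general fibre, over a point $q$ which is generic over $k_0$. Both $\C$ (through $q$) and $\overline L$ are algebraically closed extensions of $k_0(Q)$ whose transcendence degree is the continuum. So they are isomorphic over $k_0(Q)$. This isomorphism carries the fibre over $q$, with its $H$--action, to the geometric generic fibre. Hence the latter is birational over $\overline L$ to a connected commutative algebraic group on which $H$ acts by translations. As $H$ is finitely generated, all these data are defined over a finite extension of $L$. They therefore spread out over a finite cover of an open subset of $Q$.
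\end{proof}

Part (iii) is deduced from (i) and (ii) in the appendix.

\section{Symplectic maps and Liouville integrability}\label{sec5}

Let $\omega$ be a rational $2$--form on $X$ whose restriction $\omega_\alpha$ to a general fibre is closed and generically non--degenerate. Suppose that $R$ is \emph{symplectic}, that is, it preserves $\omega_\alpha+\omega_\beta$ on $X_\alpha\times X_\beta$. Let $X''\subset X'$ be the open set where $\omega$ is defined and is non--degenerate on the fibres. We take the base point in $(X'')^N$, and write $\Omega=\omega_{\alpha_1}+\dots+\omega_{\alpha_N}$ for the symplectic form on $M_a$.

An \emph{isotropic reduction} of $R$ is a germ of a complex submanifold $X^*$ at a point $o\in X''$ with two properties. First, $R$ is defined at $(o,o)$ and preserves $X^*\times X^*$. Second, $\pi:X^*\to P$ is a submersion with isotropic fibres. The fibres may be points, in which case $X^*$ is just a vacuum solution.

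\begin{prop}\label{const}
The functions $\Omega(V_{l,m},V_{l',m'})$ depend only on the parameters $a$. If $R$ has an isotropic reduction and $x^0=(o,\dots,o)$, they vanish.
\end{prop}

\begin{proof}
Fix $a$ and $\lambda$. From (\ref{sys}) we get $\omega(x_i')+\omega(y_i)=\omega(y_{i-1})+\omega(x_i)$, where $\omega(z)$ is the pull--back of $\omega$ by the variable $z$. Summing over $i$ shows that $\T_\lambda$ preserves $\Omega$. Hence so do $S_s$ and the $V_{l,m}$. For two commuting symplectic fields $V,V'$ the function $\Omega(V,V')$ is constant, since its differential is $\pm\iota_{[V,V']}\Omega$.

Given an isotropic reduction, we can solve (\ref{sys}) inside $X^*$. By uniqueness $\T_\lambda$ preserves $(X^*)^N$. So the $V_{l,m}$ are tangent to $(X^*)^N\cap M_a$. This submanifold is isotropic, and it is non--empty for all $a$ near $(\alpha_0,\dots,\alpha_0)$. Hence the constants are zero.
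\end{proof}

\begin{thm}\label{liou}
Let $R$ be a regular symplectic YB map for which the constants of Proposition \ref{const} vanish, for instance one with an isotropic reduction. Let $a$ be admissible, with every $X_{\alpha_i}$ meeting $X''$, and let $\dim M_a=2n$. Then the general fibres of $J$ on $M_a$ are isotropic, of some dimension $g\le n$. The rational integrals of $T_1,\dots,T_N$ form a field of transcendence degree $2n-g$ which is closed under the Poisson bracket. Near a general level set, $n$ independent holomorphic functions of these integrals are in involution.
\end{thm}

Thus the transfer maps are integrable in the non--commutative sense of \cite{MF}, and in the sense of Liouville near every general level set.

\begin{proof}
First take $Z=M$ in Theorem \ref{main}. For very general $x\in U$ the fibre of $J$ through $x$ lies in $\overline{\Gamma_0x}$, hence in the variety $Y$ of Proposition \ref{key}. So $\ker d_xJ$ lies in the span of the $V_i(x)$, which is isotropic. Thus the common kernel of the differentials of the $\Gamma$--invariants is isotropic at a general point of $M$.

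To reach the given $a$ we use the argument of Ziglin's lemma. Take a smooth irreducible curve $C\to P^N$ passing through $a$ and through a general point, and let $z$ be a local parameter on $C$ at a point over $a$. Put $M_C=(X'')^N\times_{P^N}C$ and $K=\C(M_C)^\Gamma$, and let $m+1$ be the transcendence degree of $K$. The common kernel of the differentials of the elements of $K$ is isotropic at a general point of $M_C$.

Consider the valuation of $\C(M_C)$ given by the order of vanishing along $M_a$, and its restriction to $K$. In an extension of valued fields the transcendence degree of the residue extension is at most that of the extension itself. So the residue field of $K$ has transcendence degree at least $m$. Choose $F_1,\dots,F_m\in K$ whose restrictions to $M_a$ are defined and independent. Then $z,F_1,\dots,F_m$ is a transcendence basis of $K$, and its differentials are independent at a general point of $M_a$. By continuity their common kernel is isotropic there too. The $F_i|_{M_a}$ are integrals, so the general fibres of $J$ on $M_a$ are isotropic.

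The field $\C(M_a)^\Gamma$ has transcendence degree $2n-g$. It is closed under the bracket because $\Gamma$ is symplectic. Since the level sets are isotropic, the induced Poisson structure on the space of values of the integrals has corank $g$. Near a general value take Darboux coordinates $p_1,q_1,\dots,p_{n-g},q_{n-g}$ and Casimir functions $c_1,\dots,c_g$. The $p_i$ and the $c_i$ are the required $n$ functions.
\end{proof}

\begin{expl}\label{ex2}
The three maps written out in Example \ref{ex1} are symplectic \cite{KP1}, and Theorem \ref{liou} applies to them for every $N$.

For the first map, conjugate $B$ to upper triangular form and let $X^*$ consist of the upper triangular matrices. Choose an invertible $o\in X^*$ for which the numbers $z_i=o_{ii}/B_{ii}$ are distinct. The diagonal entries of $P_1(o,o)$ are $\pm B_{ii}^2(z_1-z_2)\det B\neq0$, so $R$ is defined at $(o,o)$. The Sklyanin bracket has rank two at $o$, since $o$ is not proportional to $B$. The formulae preserve $X^*$, and $\pi|_{X^*}$ is a submersion at $o$ whose fibres are curves. So $X^*$ is an isotropic reduction.

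For the Adler--Yamilov map (\ref{AY}) take $X^*=\{x_1=x_2=0\}$.

The map (\ref{KdV}) commutes with the scaling $(x,\alpha)\mapsto(cx,c^2\alpha)$, which multiplies $\omega=dx_1\wedge dx_2$ by $c^2$ and conjugates $S_s$ to $S_{c^2s}$. Take $\alpha_0=0$ and $t=\alpha$. Then $\Omega(V_{1,m},V_{1,m'})$ is homogeneous in $a$ of degree $-(m+m'+1)$ and holomorphic at $a=0$. So it vanishes.
\end{expl}

\begin{rem}
The constants need not vanish. Let $x,y,\alpha,\beta\in\C^2$ and $R(x,y)=(y,\,x+\alpha-\beta)$. This is a regular YB map, symplectic for the area form. Here $\gamma_j$ adds $\alpha_j-\alpha_1$ to every $x_i$. For $N\ge3$ and general $a$ the level sets of the integrals contain the planes $x+(c,\dots,c)$, $c\in\C^2$, and these are not isotropic.
\end{rem}

\section{Equations on quad--graphs}\label{sec6}

Let the fields take values in an irreducible variety $\mathcal V$ of any dimension, and let the edges carry labels in $P$. Consider a quad--graph equation in the solved form
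$$f_2=F(f,f_1,f_{12};\alpha,\beta),$$
with $F$ rational. It defines a \emph{flip} $r$, which replaces the path $(f,f_1,f_{12})$ with labels $(\alpha,\beta)$ by the path $(f,f_2,f_{12})$ with labels $(\beta,\alpha)$. We assume that the flip is birational. The equation is \emph{consistent} if the flips satisfy (\ref{braid}) on paths of three edges. This is consistency around the cube, with the initial data placed on a path between opposite vertices. The equation is \emph{regular} if $F$ is defined at a general point with $\alpha=\beta$ and equals $f_1$ there. All equations in the list of \cite{ABS1} are regular, since they become $(f-f_{12})(f_1-f_2)=0$ at $\alpha=\beta$.

Let $N\ge3$, and let $M\cong(\mathcal V\times P)^N$ be the variety of closed paths with edges $x_i=(f_{i-1},f_i;\alpha_i)$, $i\in\Z/N$. Formula (\ref{T}) defines transfer maps on $M$. When the labels take two values $\alpha$ and $\beta$, a closed path is a set of periodic initial data on a staircase in $\Z^2$. The $T_i$ then move the staircase by one step in the direction labelled $\alpha_i$.

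\begin{thm}
Theorem \ref{main} holds for every regular consistent quad--graph equation and every $N\ge3$. In particular it applies to the periodic staircase reductions of such an equation.
\end{thm}

\begin{proof}
Replace the powers of $X$ by varieties of paths. In the proof of Proposition \ref{rev} the maps $r_1^2$ and $r_2^2$ move different vertices, so again $r^2=\id$. As a base point take a general closed path with equal labels. Since $N\ge3$, every flip is defined there and fixes it. Hence the relations of the symmetric group among $r_1,\dots,r_{N-1}$ hold on closed paths too, and $T_N\cdots T_1=\id$.

In (\ref{sys}) take $y_i=(g_i,f_i;\lambda)$ and $x_i'=(g_{i-1},g_i;\alpha_i)$. The system becomes
$$g_i=F(g_{i-1},f_{i-1},f_i;\lambda,\alpha_i),\qquad i\in\Z/N .$$
At the base point and $\lambda=\alpha_0$ the right side equals $f_{i-1}$ for all $g_{i-1}$, so the Jacobian is again the identity. In the proof of (\ref{comm}) the edges $z_{i-1},y_{i-1},x_i$ form a path, so (\ref{braid}) applies to them. The proofs of Propositions \ref{back} and \ref{fields} are otherwise unchanged. Section \ref{sec4} and the appendix use only the results of section \ref{sec3} and the finiteness of $\Gamma/\Gamma_0$.
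\end{proof}

\section{Conclusion}

For regular maps the YB equation alone forces the transfer dynamics to be a linear motion on commutative algebraic groups, as Veselov expected. Two questions remain. The proof gives no formulae for the integrals or for the groups. When $P$ is a curve, the solutions $(y,\lambda)$ of (\ref{sys}) for fixed $x$ trace an algebraic curve, which is a natural substitute for the spectral curve. One would like to relate the groups of Theorem \ref{main} to its generalized Jacobians. One would also like to know which non--regular YB maps satisfy the conclusions of the theorem.

\appendix
\section{Growth of degrees and heights}

We use the standard properties of Weil heights $h$ over a field with a product formula \cite{La}. The following estimate is essentially due to Serre \cite{Se}.

\begin{lem}\label{height}
Let $K$ be a field of characteristic zero with a product formula. Let $G$ be a connected commutative algebraic group over $\overline K$, let $\psi:G\rto\mathbb P^n$ be a rational map, and let $g_0,\dots,g_m\in G(\overline K)$. Then
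$$h\big(\psi(g_0+k_1g_1+\dots+k_mg_m)\big)=O(|k|^2)$$
on the set of $k\in\Z^m$ for which $\psi$ is defined at this point.
\end{lem}

\begin{proof}
The group $G$ is an extension of an abelian variety $A$ by a product of additive and multiplicative groups. Replacing each of these factors by $\mathbb P^1$ gives a projective compactification $\overline G$, fibred over $A$, on which $G$ acts \cite{Se}. The boundary divisor $D_\infty$ is $G$--invariant and ample on the fibres. Let $D_A$ be the pull--back of a symmetric ample divisor on $A$. Then $D_\infty+\nu D_A$ is ample for large $\nu$.

Translation by $g_i$ is an automorphism of $\overline G$ that preserves $D_\infty$, so it changes $h_{D_\infty}$ by a bounded amount. Hence $h_{D_\infty}=O(|k|)$ on our points. By the N\'eron--Tate theorem $h_{D_A}=O(|k|^2)$ on them. Finally, on the domain of $\psi$ the function $h\circ\psi$ is bounded above by an affine function of any ample height.
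\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(iii)}]
Take a normal projective model of $Z$ with hyperplane class $\eta$, so that $\deg\gamma=\gamma^*\eta\cdot\eta^{\dim Z-1}$. The prime divisors, weighted by their degrees, give $K=\C(Z)$ a product formula. If $\xi\in Z(K)$ is the generic point, then $\deg\gamma=h(\gamma\xi)$.

Let $H$ and $L$ be as in the proof of (i), with $\overline L\subset\overline K$. Let $\psi$ be the birational map from the group $G$ to the geometric generic fibre of $J$, and let $\rho(\gamma)\in G(\overline L)$ be the translation corresponding to $\gamma\in H$. The fields $K$ and $\overline L$ are linearly disjoint over $L$, so each $\gamma\xi$ is a generic point of this fibre over $\overline L$. Hence $\gamma\xi=\psi(g_0+\rho(\gamma))$ with $g_0=\psi^{-1}(\xi)$, and $\psi$ is defined at all these points. Lemma \ref{height} gives $\deg T^k=O(|k|^2)$ for $T^k\in H$. A fixed rational map increases heights at most linearly on its domain, so the bound extends to the finitely many cosets of $H$.

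For the arithmetic statement take $H,G,\rho,\psi$ as in (ii). The birational group law that $\psi$ induces on $\overline{Hx}$ sends $(\gamma x,\delta x)$ to $\gamma\delta x$. Its graph is thus the closure of a set of $\overline{\mathbb Q}$--points, so it is defined over $\overline{\mathbb Q}$. A birational group law determines a unique algebraic group over its field of definition \cite{We}. So $G$ and $\psi$, and with them the points $\rho(\gamma)=\psi^{-1}(\gamma x)$, can be taken over $\overline{\mathbb Q}$. Now apply Lemma \ref{height} with $K=\mathbb Q$, and pass to the cosets of $H$ as before.
\end{proof}

\end{document}
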